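# Spatial Coupling as an Algorithmic Technique and Three Applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that spatial coupling closes the gap between existence and efficient search on sparse random graphs. If some assignment of an uncoupled random factor graph has given local statistics, then a local algorithm reproduces these statistics on the coupled graph. The price is a factor $1+K(K-1)/(2W)$ in the density of constraints, where $K$ is the constraint size and $W$ the coupling width. No convexity, symmetry or replica symmetry is assumed.

There are three applications. The first is that, for every $K\ge3$, coupled random $K$-SAT is solved exactly in linear time at any density below the satisfiability threshold, once $W$ is large enough. The second concerns uncoupled graphs: whatever exists in a random graph can be found locally after just over half of its edges are deleted at random, and the constant one half is optimal. The third is that coupled LDGM codes approach the rate-distortion bound with a local encoder.

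## I. Introduction

Spatial coupling originated in coding [2], where it raises the belief-propagation threshold to the optimal threshold [3], [4]. Giurgiu, Macris and Urbanke [1] turned it into a proof technique. They showed that coupled and uncoupled LDPC ensembles have the same conditional entropy, so that the success of an algorithm on the first settles a question about the second. They closed by proposing the same programme for spin glasses and constraint satisfaction.

For random $K$-SAT, one half of this programme is known: coupling preserves the ground-state energy [5]. The other half asks for an efficient algorithm that works on the coupled ensemble up to the satisfiability threshold $\alpha_K$. This threshold exists for all $K\ge 3$ [7]–[9], has a variational description [10], and equals $2^K\ln2-O(1)$. Unit clause propagation on the coupled ensemble reaches about $2^{K-1}$ [6]. Without coupling, the best known algorithms stop near $2^K\ln K/K$ [11], and low-degree algorithms fail beyond a constant multiple of that density [12]. Unlike in decoding, there is no planted solution, and near $\alpha_K$ replica symmetry is expected to be broken.

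In this paper we supply the second half. Theorem 1 converts existence on the uncoupled graph into a local algorithm on the coupled graph, for arbitrary local constraints. Theorem 2 removes the remaining small fraction of errors for $K$-SAT. Corollaries 3 and 4 are the other two applications.

The proof replaces the unknown solution by a planted one. We approximate its local law by a Markov process on the tree, and use a first moment argument to bound the Bethe potential of that process. Threshold saturation then shows that, after coupling, a distant boundary carries almost no information. This allows us to insert the edges in rounds and to repair the assignment locally.

Several ingredients have antecedents.

- Typical processes, annealed entropy and Markov approximations come from [13]–[16]. Shriver [17] showed that Markov chains above the Kesten–Stigum bound are not typical; Proposition 8 is a nonlinear obstruction of the same kind.
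- The rewiring in Section VI is in the spirit of Ornstein and Marton [18].
- Section VII adapts the potential-function method of [4]. The new point is an error bound that is proportional to the information and independent of the alphabet.
- Sampling by edge insertion is due to Efthymiou [19]. See [20] for another link between non-reconstruction and sampling.
- Section IX uses whitening [21]. Its deletion argument is modelled on those used for plain satisfiability in [8]–[10].

Our algorithms are lookup tables whose size is independent of the number of variables but may be enormous. We make no claim about practical decimation algorithms.

## II. Preliminaries

### A. Simple ensembles

A factor graph has $n$ checks, each with $K\ge2$ numbered sockets, and variables with $Kn$ numbered sockets in total. Every node has a *kind*. There are finitely many kinds of checks and countably many kinds of variables. The kind $\kappa$ determines the degree $d_\kappa$.

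The list of kinds may be random. We require that the counts of the kinds, divided by $n$, converge uniformly in $\ell^1$ to numbers $\lambda_\kappa$, with $\sum\lambda_\kappa d_\kappa=K$ over the variable kinds. Given the list, the graph $G$ is a uniformly random bijection between variable sockets and check sockets. The ensemble is *bounded* if there are finitely many kinds.

Random $K$-SAT has this form, after conditioning on an event of probability $1-o(1)$. The kind of a clause is its sign pattern, and the kind of a variable is its degree. Random graphs have this form with $K=2$.

### B. Coupled ensembles

Fix integers $L,W\ge1$ and $t\in(0,1]$. Put a copy of the variables at each position $z=1,\dots,L+W-1$. Each socket at position $z$ chooses a check position $c$ uniformly in $\{z-W+1,\dots,z\}$. If $1\le c\le L$, it is active with probability $t$. All other sockets are idle. At each check position, the active sockets are grouped at random into checks with independent kinds drawn from $\lambda$.

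The local limit is the *coupled tree*. It is obtained from the limit tree of the simple ensemble by choosing positions outward from the root and deleting the branches behind idle sockets. The children of a check at $c$ have independent uniform positions in $\{c,\dots,c+W-1\}$.

### C. Local statistics and local algorithms

An assignment $\sigma$ gives each variable a spin from a finite alphabet. The depth-$r$ *view* of a node is its computation tree of depth $r$, with kinds, socket numbers and spins. The depth-$r$ *statistics* of $(G,\sigma)$ are the counts of these views divided by $n$. A *process* $X$ is a limit of such statistics at all depths.

The *weight* of a set $\mathcal A_n$ of pairs is $\sum_{(G,\sigma)\in\mathcal A_n}\mathbb P(G)$. We say that $\mathcal A_n$ converges to $X$ if the statistics of its members converge uniformly to $X$ and a vanishing fraction of their nodes lie on cycles of any fixed length. In a bounded ensemble, linearly many short cycles occur with probability $e^{-\omega(n)}$. So the last condition costs nothing for sets of weight $e^{-O(n)}$.

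Let $Z_j(G)$ count the assignments whose depth-$j$ statistics are within $1/j$ of those of $X$. We call $X$ *typical* if
$$\limsup_{n\to\infty}\frac1n\log\mathbb P(Z_j\ge1)=0\qquad\text{for every }j.$$
Let $X^{\rm coup}$ be the assignment of the coupled tree obtained by drawing a tree and its spins from $X$, and then drawing positions and idle sockets independently of the spins.

A *local algorithm* computes each spin from a ball of fixed radius, using kinds, positions and independent random numbers at the nodes.

## III. Outline of the results

### A. Comparison of simple and coupled ensembles

Put
$$t_W=\Big(1+\frac{K(K-1)}{2W}\Big)^{-1}.$$

**Theorem 1.** *Let $X$ be typical for a simple ensemble, and let $t<t_W$. For all $L$, $R$ and $\varepsilon>0$ there is a local algorithm on the coupled tree with the following property. Around a check or a variable at any position, the law of its output on the ball of radius $R$ is within $\varepsilon$ of $X^{\rm coup}$ in total variation.*

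The proof is completed in Section VIII.

As an illustration, let each check earn a payoff that depends on its kind and its $K$ spins. Let $g^*$ be the limit superior of the expected optimal payoff per check in the simple ensemble. By compactness, some typical process has payoff at least $g^*$. Hence a local algorithm earns $g^*-\varepsilon$ per check on the coupled ensemble.

### B. Solving coupled $K$-SAT up to the threshold

The coupled formula of [5], [6] has $N$ variables at each variable position and $\lfloor\alpha N\rfloor$ clauses at each check position. A clause at $c$ consists of $K$ independent uniform literals from positions $c,\dots,c+W-1$.

**Theorem 2.** *Let $K\ge3$, let $L,W\ge1$, and suppose that*
$$\alpha<\frac{\alpha_K}{1+K(K-1)/(2W)}.$$
*There is a randomized algorithm that runs in time $O(N)$ and finds a satisfying assignment of the coupled formula with probability tending to one as $N\to\infty$.*

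The proof is in Section IX. For $\alpha>\alpha_K$ the uncoupled ground-state energy is positive [10]. The coupled energy has the same limit as $L\to\infty$ [5], so long chains are then unsatisfiable with high probability. Thus, as $L\to\infty$ and then $W\to\infty$, *the linear-time threshold of coupled $K$-SAT equals its satisfiability threshold.*

### C. A universal factor of two

Taking $L=W=1$ and $K=2$ in Theorem 1 gives a statement without any coupling.

**Corollary 3.** *Let $X$ be typical for a random graph with a given degree distribution. Keep each edge independently with probability $t<1/2$. The restriction of $X$ to the remaining graph is a limit of local algorithms.*

For example, local algorithms on Erdős–Rényi graphs of mean degree $td$ reach the independence ratio of mean degree $d$. That ratio is asymptotic to $2\ln d/d$ [22]. Local algorithms at mean degree $td$ reach at most $(1+o(1))\ln d/(td)$ [23]. So $1/2$ cannot be increased, and independent sets are a worst case among all local problems.

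### D. Lossy compression

In a check-regular LDGM code, each code bit is the sum of $K$ random information bits. Take the source bit as the kind of the check, and agreement with it as the payoff. Under optimal encoding, the distortion of the uncoupled ensemble tends to the Shannon limit as $K\to\infty$ [24]. Coupling multiplies the rate by $(L+W-1)/(tL)$. Choosing $K$, then $W$, then $L$ large gives the following.

**Corollary 4.** *For the binary symmetric source, coupled check-regular LDGM ensembles with a local encoder come arbitrarily close to every point of the rate-distortion curve.*

Numerical evidence for this, using a decimation encoder, was given in [25].

## IV. Some useful lemmas

In Sections IV–VII the ensemble is bounded, with maximum degree $D$.

### A. Markov processes

A *Markov model* $M$ has finitely many edge types $a$ and node types $v$. A node type specifies a kind, possibly a spin, and an edge type at each socket. Node types have frequencies $p(v)$, summing to $\lambda_\kappa$ within each kind. The type at a random variable socket and the type at a random check socket must have the same law $\rho$.

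The model defines a labelled tree. Across an edge of type $a$, attach a node of the opposite class, choosing among the pairs ($v$, socket of type $a$) with probability proportional to $p(v)$. The *annealed entropy* is
$$F(M)=\sum_\kappa\lambda_\kappa H(v\mid\kappa)-K\,H(\rho).$$

A process $X$ has a Markov approximation $X_r$ for each $r\ge1$. The node types are the depth-$r$ views. The type of an edge consists of the views of its two ends, each directed away from the edge and truncated at depth $r-1$. Induction on the depth shows that, whenever these types agree across all edges, they are the actual views. In particular, $X_r$ and $X$ have the same depth-$r$ statistics, and exchanging the ends of two edges of the same type changes no depth-$r$ view.

**Lemma 5** (cf. [13], [14], [16]).

1. *The expected number of labellings of $G$ by types from a fixed finite set, agreeing across edges and with frequencies within $\epsilon$ of $p$, is at most $\exp(n(F(M)+o_\epsilon(1)))$ for large $n$.*
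2. *The numbers $F(X_r)$ decrease to a limit $f(X)$. If $f(X)>-\infty$, there are sets of weight at least $e^{nf(X)-o(n)}$ converging to $X$.*

*Proof.* There are $\exp(n\sum\lambda_\kappa H(v|\kappa)+o(n))$ labellings with frequencies $p+o(1)$. A uniform bijection respects a balanced one with probability $e^{-KnH(\rho)+o(n)}$. This proves (1).

The same count applies if we match all but $o(n)$ sockets by type. For $M=X_r$, the types then equal the views outside $o(n)$ nodes. This gives pairs of weight $e^{nF(X_r)-o(n)}$ with the depth-$r$ statistics of $X$. Comparison with (1) gives monotonicity, and a diagonal argument gives the last claim. ∎

### B. Channels and density evolution

Fix $M$. A *channel* takes an edge type with prior $\rho$ as input. We identify it with the law of the posterior, so channels form a compact space.

We write $x\preceq x'$ if $x$ is degraded with respect to $x'$. Monotone sequences converge. The useless channel is $\Delta_0$, the perfect channel is $\Delta_\infty$, and $E_\beta x=(1-\beta)x+\beta\Delta_0$. In a mixture, the receiver knows which component was used.

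Choose a random check socket, and observe the types at the other sockets of its check through independent copies of $y$. These observations, together with the kind and the socket number, form a channel $Cy$ for the type of the chosen socket. Define $Vx$ in the same way at variables. Both maps preserve degradation.

Let $I(x,y)$ be the mutual information between the outputs of $x$ and $y$ on a common input. If $Z_i$ observes socket $i$ of a check through $y_i$, let
$$\phi(y_1,\dots,y_K)=\sum_{\text{check kinds }\kappa}\lambda_\kappa\,\mathrm{KL}\Big(P_{Z_1\dots Z_K\mid\kappa}\,\Big\|\,\bigotimes_i P_{y_i}\Big),$$
where $P_y$ is the output law of $y$ under $\rho$. Write $\phi(y)=\phi(y,\dots,y)$, and let $\psi(x)$ be the corresponding sum over variable kinds.

These functionals are affine in the channel at each socket, and we extend them linearly to differences. They are continuous, as are $C$ and $V$, because all are given by integrals of bounded continuous functions of independent posteriors.

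**Lemma 6.** *Upgrading one argument of $\phi$ gives a nonnegative increment, and this increment grows when the other arguments are upgraded. Moreover,*
$$\sum_{i=1}^K\phi(y,\dots,\underset{i}{u-\Delta_0},\dots,y)=K\,I(Cy,u).\tag{1}$$
*The same statements hold for $\psi$ and $V$. In particular $I(Cy,y)\le\phi(y)$.*

*Proof.* We may take $Z_i$ to be a function of its upgrade $Z_i'$. By the chain rule, the increment is the expected divergence of the law of $Z_i'$ given $(\kappa,Z_1,\dots,Z_K)$ from its reference law given $Z_i$. This is nonnegative. By convexity of divergence it grows under finer conditioning. When $Z_i$ is trivial, its average over $i$ is $I(Cy,u)$. ∎

For pairs $w=(x,y)$ and $w'=(x',y')$, set
$$Tw=(Cy,Vx),\qquad \Psi(w)=\psi(x)+\phi(y),\qquad \langle w,w'\rangle=KI(x,y')+KI(x',y).$$
The *Bethe potential* is
$$B(w)=\Psi(w)-\tfrac12\langle w,w\rangle .$$
If $w\preceq w'$, then
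$$\Psi(w')-\Psi(w)\ge\langle Tw,w'-w\rangle,\qquad\langle w'-w,w'-w\rangle\ge0.\tag{2}$$
The first inequality follows from Lemma 6 by upgrading one socket at a time. The quantity in the second is $2K$ times a conditional mutual information.

**Lemma 7.** *For every channel $x$ and $0<\gamma<1/2$, there is a channel $\nu$ with finitely many outputs such that $E_\gamma x\preceq\nu\preceq(1-2\gamma)x+2\gamma\Delta_\infty$.*

The proof is in Appendix A.

## V. The first moment bound

**Proposition 8.** *Suppose that $w\preceq E_\beta Tw$ for some $\beta>0$. Let $\mathcal G_n$ be sets of graphs carrying labellings that converge to the tree process of $M$. Then*
$$\limsup_n\frac1n\log\mathbb P(\mathcal G_n)\le-B(w).$$

*Proof.* We construct many further labellings on each graph in $\mathcal G_n$ and compare their number with its expectation. Let $\gamma\le\beta/(2D)$. Constants in $O(\gamma)$ depend only on $M$.

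*Step 1: a stable fixed point.* Apply Lemma 7 to both components of $w$ to get $\nu$, and put $Su=(1-2\gamma)Tu+2\gamma\Delta_\infty$. Since $TE_\delta w\succeq E_{D\delta}Tw$,
$$S\nu\succeq SE_\gamma\nu\succeq(1-2\gamma)E_{2D\gamma}Tw+2\gamma\Delta_\infty\succeq\nu.\tag{3}$$
So $S^\ell\nu$ increases to a fixed point $\pi$ of $S$.

The functional $(1-2\gamma)\Psi(u)+2\gamma\langle\Delta_\infty,u\rangle-\frac12\langle u,u\rangle$ is within $O(\gamma)$ of $B(u)$. By (2), it increases by at least $\frac12\langle Su-u,Su-u\rangle\ge0$ when $u$ is replaced by $Su\succeq u$. Together with the bounds of Lemma 7, this gives
$$B(\pi)\ge B(\nu)-O(\gamma)\ge B(w)-O(\gamma).\tag{4}$$

*Step 2: messages.* For each directed edge $s$ of the tree, independently, let $O_s$ reveal its type with probability $2\gamma$ and be blank otherwise.

On the branch behind $s$, draw independent $\pi$-posteriors at depth $\ell$, given the types there. Propagate them towards $s$ by Bayes' rule, using the $O$'s. Since $S\pi=\pi$, these laws are consistent in $\ell$. They define messages $Y$ on the whole branch, and $Y_s$ is the posterior of the type of $s$ given all kinds, socket numbers, $O$'s and $Y$'s on it.

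Pass each message $Y_{s'}$ independently through a kernel that degrades $\pi$ to $\nu$. Call the result $Z_{s'}$.

Let $\hat Y^\ell$ be the posterior at $s$ computed from the $Z$'s at depth $\ell$ and the $O$'s at smaller depth. Let $\tilde Y^\ell$ be the same posterior after each of these $Z$'s is erased with probability $\gamma$. Both are conditional expectations of $Y_s$. By (3), their channels lie between $S^{\ell-1}\nu$ and $\pi$. Their second moments therefore converge to that of $Y_s$, so both converge to $Y_s$ in $L^2$.

*Step 3: $Y_s$ is a function of the types and the $O$'s* (it is endogenous, in the terminology of [26]). Condition on the types down to depth $\ell$ and on the $O$'s at smaller depth. The $Z$'s at depth $\ell$ are then independent.

For a function of independent variables, the Hoeffding decomposition shows that hiding each variable with probability $\gamma$ leaves at least a fraction $\gamma$ of the variance unexplained. So the expected conditional variance of $\hat Y^\ell$ is at most $\gamma^{-1}\mathbb E|\hat Y^\ell-\tilde Y^\ell|^2$. This tends to zero, which proves the claim.

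We may therefore define $Y_s$ on all directed edges of the full tree by this function. We then draw all the $Z_s$ conditionally independently.

*Step 4: a new model.* Let $U_s^\ell$ record the kinds, socket numbers, $O$'s and $Z$'s on the branch behind $s$, down to depth $\ell$ and in the direction of $s$. Its channel $w_\ell$ lies between $S^\ell\nu$ and $\pi$. Label each edge by its two records. The law of the labels around a node defines a Markov model $M_\ell$.

The labels around a node are determined by its incoming records and its outgoing pairs $(O_s,Z_s)$. Below, sums over $s$ run over the two directions of a random edge. The incoming records contribute $K\sum_sH(U^\ell_s)-\Psi(w_\ell)$ to the node term of $F(M_\ell)$. The edge term is $K\sum_sH(U^\ell_s)-\frac12\langle w_\ell,w_\ell\rangle$. Hence
$$F(M_\ell)\le-B(w_\ell)+K\sum_sH(O_s,Z_s\mid\mathcal I_s^\ell),$$
where $\mathcal I^\ell_s$ consists of the kind, the socket number and the other incoming records at the tail of $s$.

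By Step 2, $O_s$ and $\mathcal I_s^\ell$ determine $Y_s$ in the limit. With $h_2$ the binary entropy, we get
$$\limsup_\ell F(M_\ell)\le-B(\pi)+\mathcal H+O(\gamma),\qquad\mathcal H=K\sum_s\big[h_2(2\gamma)+H(Z_s\mid Y_s)\big].\tag{5}$$

*Step 5: counting.* Take $G\in\mathcal G_n$ with its labelling, and sample the $O$'s. Then sample the $Z_s$ independently, each from its conditional law on the tree given the types and $O$'s within depth $k$.

The total entropy is at least $n\mathcal H-o(n)$. By Step 3, the frequencies of the resulting records converge in probability to those of $M_\ell$, as $n\to\infty$ and then $k\to\infty$. The law of large numbers now shows that, for any $\epsilon>0$, the graph $G$ has at least $e^{n\mathcal H-o(n)}$ labellings within $\epsilon$ of $M_\ell$.

Lemma 5 and Markov's inequality bound the exponent of $\mathbb P(\mathcal G_n)$ by $F(M_\ell)-\mathcal H$. Apply (4) and (5), and let $\gamma\to0$. ∎

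## VI. Rewiring

Proposition 8 needs statistics that are Markov at every depth. We now obtain them by changing few edges.

**Lemma 9.** *There is a function $\delta(\epsilon)$, depending only on $K$ and tending to zero with $\epsilon$, with the following property. Suppose that $F(X_r)-f(X)<\epsilon$, and that sets $\mathcal A_n$ of weight $e^{-O(n)}$ converge to $X$. Then there are sets $\mathcal A_n'$ converging to the Markov process $X_r$ such that, for large $n$,*
$$\mathrm{weight}(\mathcal A'_n)\ge e^{-\delta n}\,\mathrm{weight}(\mathcal A_n).$$
*Each pair in either set is obtained from a pair in the other by changing at most $\delta n$ edges and keeping $\sigma$.*

*Proof.* Fix large integers $m$ and $R$. Label a pair $(G,\sigma)$ by the types of $X_r$. Give each edge an independent uniform mark in $\{1,\dots,m\}$, written on both of its sockets. We process the marks in increasing order.

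At step $j$, the *context* of a socket is its depth-$R$ view in the current graph of edges with marks below $j$. This view includes node types and the marks on all sockets.

For each edge type $a$, consider the $b=b_{j,a}$ edges of type $a$ and mark $j$. Tabulate them by the contexts of their two ends, and let $I_{j,a}$ be the mutual information of this table. Choose an integer *target table* with the same margins, with entries within $O(1)$ of the product of the margins divided by $b$. In each cell, cut a uniformly random set of edges whose size is the excess over the target. Rematch the cut sockets uniformly among the matchings that produce the target table.

Call the final graph $G'$. By Pinsker's inequality, the number of edges cut satisfies
$$c_{j,a}\le b_{j,a}\sqrt{I_{j,a}/2}+O(1).\tag{6}$$

*Few edges are cut.* The tables, divided by $n$, converge in probability to limits that depend only on $X$. To see this, use induction on $j$ for the local statistics of the graph containing both old and new edges. Each step selects uniform subsets of locally defined classes and matches such subsets uniformly. Exploring across a new edge therefore reveals, asymptotically, an independent neighbourhood from the appropriate class. Explorations from two random roots are asymptotically independent. Classes of size $o(n)$ have no effect.

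In particular, $\frac1n\sum b_{j,a}I_{j,a}$ tends to a number $\Theta$ that is the same for every sequence converging to $X$.

To bound $\Theta$, fix a labelling of the nodes and let $G$ be uniform among the graphs respecting it. Given the marks on the sockets, the classes $(j,a)$ are independent uniform matchings. The contexts at step $j$ depend only on earlier steps. A given table has probability $n^{O(1)}e^{-bI}$, and there are $n^{O(1)}$ tables. Thus
$$\mathbb E\exp\Big(\sum b_{j,a}I_{j,a}\Big)\le n^{O(1)}.$$
Sum over labellings using Lemma 5(1), and restrict to the sets given by Lemma 5(2). We obtain $f(X)+\Theta\le F(X_r)$, so $\Theta<\epsilon$.

By (6) and the Cauchy–Schwarz inequality, with high probability at most a fraction $\gamma=\sqrt\epsilon$ of the edges is cut. This bound does not depend on $m$ or $R$.

*The result is nearly Markov.* Consider a finite tree of diameter at most $R$, with prescribed node types $v_u$, marks on all sockets, and edges of types $a_e$. Suppose its edges have distinct marks. We claim that its number of copies in $G'$, divided by $n$, tends to the Markov value
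$$\prod_up(v_u)m^{-\deg u}\Big/\prod_e\big(K\rho(a_e)/m\big).$$
For a single node this is clear. Otherwise, remove the edge with the largest mark. The presence of each remaining piece is determined by a context at that step. Because the target table is a product, the number of copies is the product of the two counts divided by $b_{j,a}$, up to $O(1)$. The claim follows by induction.

Under the Markov law, a ball of fixed radius has a repeated mark with probability $O(1/m)$. So the statistics of $G'$ at each fixed depth up to $R/2$ are within $O(1/m)+o(1)$ of those of $X_r$.

*Little weight is lost.* Fix $G'$, $\sigma$, the marks and the set of rematched edges. At most $\prod c_{j,a}!$ graphs $G$ are compatible with these data.

The table of the $c$ rematched edges of one class is bounded entrywise by the target table. So $c$ times its mutual information is at most $c\log(b/c)+O(\log n)$. There are therefore at least $n^{-O(1)}c!\,(c/b)^c$ matchings with that table, and one of them was chosen uniformly.

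Sum over $G$ and over sets of at most $\gamma Kn$ rematched edges, and average over the marks. For $\gamma\le1/e$, the transition probabilities into $(G',\sigma)$ add up to at most $e^{2Kh_2(\gamma)n+o(n)}$. Also $\mathbb P(G')=\mathbb P(G)$.

Let $\mathcal A'_n$ consist of the successful outputs, and let $R$ and $m$ grow slowly with $n$. ∎

## VII. Threshold saturation

Fix $M$, and consider density evolution on the half-infinite chain with checks at all positions $c\ge1$:
$$x_c=C\bar y_c,\qquad y_z=V\bar x_z,$$
$$\bar y_c=\frac1W\sum_{z=c}^{c+W-1}y_z,\qquad\bar x_z=E_{1-t}\,\frac1W\sum_{c=z-W+1}^{z}x_c.$$
Here $x_c=\Delta_0$ for $c\le0$.

Started from $\Delta_\infty$, the iterates decrease to a fixed point, and they dominate the iterates on every finite chain. By induction they are increasing in the position. So the fixed point has limits $x,y$ at $+\infty$, which satisfy
$$x=Cy,\qquad y=V\bar x,\qquad\bar x=E_{1-t}x.$$
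We call $\phi(y)$ the *residual information* of $M$.

**Lemma 10.** $B(\bar x,y)\ge(1-t/t_W)\,\phi(y)$.

*Proof.* By (2), for $z\ge0$,
$$\psi(\bar x_{z+1})-\psi(\bar x_z)\ge\frac{Kt}W\big[I(x_{z+1},y_z)-I(x_{z-W+1},y_z)\big].$$
Put $\delta_c=\bar y_c-\bar y_{c-1}=(y_{c+W-1}-y_{c-1})/W$. Sum over $z$, using $\psi(\bar x_0)=0$, and collect the terms containing $x_c$:
$$\psi(\bar x)\ge KI(\bar x,y)-t\sum_{c\ge1}KI(x_c,\delta_c).\tag{7}$$

By (1), $KI(x_c,\delta_c)=\sum_i\phi(\bar y_c,\dots,\delta_c,\dots,\bar y_c)$. By telescoping, this equals $\phi(\bar y_c)-\phi(\bar y_{c-1})$ plus one term for each pair $i<j$. That term has $\delta_c$ in places $i$ and $j$, and $\bar y_c$ or $\bar y_{c-1}$ elsewhere.

Expand $\delta_c$ in place $j$. By Lemma 6, we may drop the part containing $-y_{c-1}$ and upgrade all places other than $i$ to $y$. The term is thus at most $\frac1W\phi(y,\dots,\delta_c,\dots,y)$. Its sum over $c$ telescopes to at most $\phi(y)/W$. Hence
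$$\sum_{c\ge1}KI(x_c,\delta_c)\le\Big(1+\binom K2\frac1W\Big)\phi(y).$$
Substitute this in (7) and add $\phi(y)$ to both sides. ∎

**Proposition 11.** *Let $X$ be typical, $t<t_W$ and $\varepsilon>0$. For all large $r$ the following hold.*

1. *The residual information of $X_r$ is at most $\varepsilon$.*
2. *Along a subsequence, with probability at least $e^{-o(n)}$, the graph $G$ is within $\varepsilon n$ edge changes of a graph $G'$ with an assignment $\sigma$, such that these pairs $(G',\sigma)$ converge to $X_r$.*

*Proof.* Let $\zeta_j$ be the supremum of the numbers $u$ for which $\limsup\frac1n\log\mathbb P(Z_j\ge e^{nu})=0$. The $\zeta_j$ are nonnegative and decrease to a limit $\zeta$.

By a diagonal argument, along a subsequence there are sets of graphs of probability $e^{-o(n)}$, each graph carrying at least $e^{n\zeta-o(n)}$ assignments, such that the resulting pairs $\mathcal A_n$ converge to $X$. Lemma 5 gives $f(X)\ge\zeta\ge0$.

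Fix $\xi>0$, and choose $j$ with $\zeta_j<\zeta+\xi$. Graphs with $Z_j\ge e^{n(\zeta+\xi)}$ are exponentially rare, so we may remove them. Now apply Lemma 9 with $r\ge j$ so large that $\delta$ is small in terms of $j$, $\xi$ and $\varepsilon$. This proves (2).

Take a graph $G'$ occurring in $\mathcal A_n'$, and a graph $G$ occurring in $\mathcal A_n$ within $\delta n$ changes of it. Every $\sigma$ with $(G',\sigma)\in\mathcal A'_n$ is counted by $Z_j(G)$. So there are at most $e^{n(\zeta+\xi)}$ such assignments. The weight of $\mathcal A_n'$ is at least $e^{n(\zeta-\xi)}$. The graphs occurring in it therefore have probability at least $e^{-2\xi n}$.

For small $\beta$, the pair $w=(\bar x,E_\beta y)$ satisfies $w\preceq E_\beta Tw$, because $CE_\beta y\succeq E_{K\beta}x$ and $t<1$. Proposition 8 gives $B(w)\le2\xi$. Let $\beta\to0$ and use Lemma 10:
$$(1-t/t_W)\,\phi(y)\le2\xi.$$
Since $\xi$ is arbitrary, (1) follows. ∎

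## VIII. The algorithm

*Proof of Theorem 1.* Choose a large finite set of kinds. Split every variable of any other kind into variables of degree one, each with the original spin. This is a local operation. It produces a bounded ensemble, preserves typicality, and affects a given ball with arbitrarily small probability. So we may assume that the ensemble is bounded.

Take $M=X_r$ with $r\ge R$ and with small residual information $\phi(y)$, using Proposition 11. We call $M^{\rm coup}$ the *planted tree*. On balls of radius $R$ it has the same law as $X^{\rm coup}$. We call the input the *real tree*.

Fix large integers $\ell$ and $m$. Give the edges of both trees independent uniform marks in $\{1,\dots,m\}$. A *$j$-cluster* is a component of the edges with marks at most $j$. Its nodes carry their kinds and positions, and the mark, activity and target position of every socket.

At stage $j$, each real node $u$ holds a labelled *virtual cluster* rooted at $u$. We maintain three properties.

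- Given the data at $u$, it has the law of a planted $j$-cluster.
- It depends only on the real $j$-cluster of $u$ and the random numbers there.
- Every real edge with mark at most $j$ is either accepted or rejected. The ends of an accepted edge hold the same virtual cluster, and are joined in it by that edge.

At stage $0$, each node draws a type given its kind. We now describe stage $j$. Call a socket with mark $j$ *new*.

*Hiding.* A new socket is *isolated* if its virtual $(j-1)$-cluster has no other new socket within distance $2\ell$. For each isolated socket, hide the types of all nodes of that cluster at distance less than $\ell$ from its node. Everything else is *visible*.

Given the visible data of a cluster, its hidden regions are independent, by the Markov property. So the types of its new sockets are independent. Let $\pi_s$ be the conditional law of the type of $s$, and put
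$$Q(s,s')=\sum_a\pi_s(a)\pi_{s'}(a)/\rho(a).$$

A planted $j$-cluster is a tree of $(j-1)$-clusters joined at new sockets. Relative to independent clusters, each joining edge contributes the density $\mathbf 1\{a=a'\}/\rho(a)$. Integrating out the hidden regions replaces this factor by $Q$. Thus the visible cluster attached at $s$ has law $Q(s,\cdot)\mu$, where $\mu$ is the unconditioned law of a visible cluster with a distinguished new socket at the appropriate positions.

*Joining.* Every new socket of a real node has a real partner. The visible cluster of that partner has law $\mu$. It is independent of everything explored before it, because the input is a tree.

Accept the edge with probability $\min(1,Q)$, which is symmetric in its two ends. If the edge is rejected, each end attaches a privately generated cluster with law proportional to $(Q-1)_+\mu$. At new sockets of nodes that are not real, attach a privately generated cluster with law $Q\mu$. Private clusters use the random numbers of the real node from which they hang.

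At every new socket, the attached cluster then has law $Q\mu$. So the visible data of the joined tree have exactly the planted law.

*Resampling.* At each joining edge, draw the adjacent hidden regions from their planted conditional law given the visible data. These draws involve disjoint finite regions. The three properties now hold at stage $j$.

Each stage increases the radius of dependence by a bounded amount. After stage $m$, each variable outputs the spin in its type. This is a local algorithm.

It remains to bound the probability that a real edge is rejected. This probability is $\mathbb E(1-Q)_+$, the total variation distance between the planted joint law of the two visible clusters and their product law.

Both sockets are isolated except with probability $O_\ell(1/m)$. In that case, each visible cluster can be generated from the unlabelled branch down to depth $\ell$ and the edge types at depth $\ell$. These observations are the outputs of the $\ell$-th iterates of density evolution. In the limit their mutual information is at most $I(x,y)\le\phi(y)$. By Pinsker's inequality, the rejection probability is at most
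$$\sqrt{\phi(y)/2}+o_\ell(1)+O_\ell(1/m).$$

If no edge within distance $R$ of the root is rejected, the real and virtual balls coincide. The expected number of such rejections is bounded by the last expression times a constant that does not depend on $M$, $\ell$ or $m$. Choose $r$, then $\ell$, then $m$ large. ∎

At an arbitrarily small further cost, the output can be made a function of finitely many random bits. It then takes constant time per node. On finite coupled graphs, its statistics converge in probability to those on the tree.

## IX. Proof of Theorem 2

Theorem 1 leaves a small fraction of the clauses violated. We first identify approximate solutions that can be repaired, and then show that such solutions exist. Fix $t<t_W$ and $\alpha_0$ with $\alpha/t<\alpha_0<\alpha_K$.

### A. Repairing an approximate solution

A variable *supports* a clause if it supplies the only true literal of that clause. Initially no variable is white. A variable is white at round $i+1$ if every clause that it supports contains another variable that is white at round $i$. Its *rank* is the first round at which it is white. A clause is *$\ell$-defective* if it is violated or contains a variable of rank greater than $\ell$.

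**Lemma 12.** *There is a constant $A=A(K,\alpha,L,W)$ such that, for each fixed $\ell\ge1$, the coupled formula has the following property with high probability. Every assignment with at most $e^{-A\ell}N$ $\ell$-defective clauses can be turned into a satisfying assignment in linear time.*

*Proof.* The expected number of subgraphs of the factor graph with $s$ nodes and $\lceil(1+\gamma)s\rceil$ edges is at most $[C(s/N)^\gamma]^s$ for $s\le N$. Take $\gamma=1/(12\ell)$ and enlarge $C$. With high probability the following two statements hold, the second by the law of large numbers.

(a) Every subgraph with $1\le s\le e^{-C\ell}N$ nodes has fewer than $(1+1/(12\ell))s$ edges.

(b) The squared sizes of the balls of radius $2\ell+1$ sum to at most $e^{C\ell}N$.

For each supported clause that is not defective, choose an *escape*: a variable in it whose rank is smaller than that of the supporter. Declare the $m_0$ defective clauses to be *sources*. Apply the following rules for as long as possible.

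- Release every variable of a source.
- If a released variable supports a clause that is not a source, release the escape of that clause.
- If a clause has at least two true literals and all their variables are released, make it a source.

Each new source is joined to earlier sources by two escape paths. Adding it and these paths to a witness graph adds at most $4\ell$ nodes, and raises the number of edges minus nodes by at least one. After $2m_0$ new sources we would have at most $9\ell m_0$ nodes and at least $m_0$ more edges than nodes. For large $A$ this contradicts (a).

So there are at most $3m_0$ sources. By (b) and the Cauchy–Schwarz inequality, at most $e^{-C\ell}N$ nodes are involved if $A$ is large.

The *residual formula* consists of the sources and of the other clauses with a released supporter. Each of the latter is shortened to its supporter and its escape. Every remaining clause has a true literal on a variable that is not released. So it suffices to satisfy the residual formula.

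We claim that the pure literal rule does so. Otherwise, some nonempty subformula has no pure literal, and its factor graph has minimum degree at least two. A variable of degree two between two shortened clauses occurs with both signs, so it is the supporter in one and the escape in the other. Ranks are therefore strictly monotone along paths of nodes of degree two. Such paths have at most $2\ell+1$ nodes and cannot close into cycles.

If the remaining nodes have total degree $d$, there are at most $d(\ell+1)$ nodes in all, and at least $d/6$ more edges than nodes. This contradicts (a). All the steps can be implemented with queues in linear time. ∎

### B. Plans

Lemma 12 requires the fraction of defects to decay quickly in $\ell$. We arrange this on the *uncoupled* formula.

For a formula and an assignment, let $p_i(v)$ be the probability that $v$ is not white at round $i$ when its computation tree is given random positions and idle sockets as in Section II-B. We take the maximum over the position of $v$. Deleting clauses can only decrease $p_i$, and
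$$p_{i+1}(v)\le\sum_{c\text{ supported by }v}\ \prod_{u\in c\setminus v}p_i(u).\tag{8}$$

Fix integers $D,\ell_0\ge1$. A *$j$-plan* consists of an assignment, a set of *discarded* variables, and a level in $\{0,\dots,j\}$ for every other variable. The clauses without discarded variables must obey two rules.

- Those with all variables at level $0$ form the *core*. The core is satisfied, has variable degrees at most $D$, and has $p_{\ell_0}\le1/(2D)$ everywhere.
- Every other clause has a true literal whose level is strictly below the largest level in that clause.

The *cost* is the number of discarded variables. Discarding a variable or deleting a clause preserves the rules. So adding a clause raises the minimum cost by $0$ or $1$, and the minimum cost is exponentially concentrated on the scale $N$.

Let $e_j(\alpha')$ be the limit inferior of the expected minimum cost divided by $N$, for $N$ variables and a Poisson number of clauses with mean $\alpha'N$. Fixing the number of clauses gives the same value.

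**Lemma 13.** *For every $\epsilon>0$ there are $D$ and $\ell_0$ with $e_0(\alpha_0)\le\epsilon$.*

*Proof.* Choose $D$ so that variables of larger degree have density at most $\epsilon/2$, and split them as in Section VIII. Since $\alpha_0<\alpha_K$, the split ensemble has a typical process $X$ in which all clauses are satisfied. The same is then true of the clauses in $X_r$. Apply Proposition 11.

Let $q$ be the probability that the output of $y$ determines the spin of the variable on its edge. Consider the event that all $K$ observations at a clause determine false literals. It has probability $(q/2)^K$ under the reference law in the definition of $\phi$, because the signs are uniform. It has probability zero under $X_r$. Hence $(q/2)^K\le\phi(y)$, and $q$ is arbitrarily small for large $r$.

A variable that never becomes white supports a clause whose other variables never become white. By unit propagation, the spins of those variables are determined by the edge types at any depth in their own branches. Determining a spin is a closed condition on the posterior, and its probability is monotone under degradation. So in the planted tree, a variable at any position stays non-white with probability at most $DKq$.

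Choosing $r$ and then $\ell_0$ large therefore makes the event $p_{\ell_0}>1/(2D)$ arbitrarily rare under $X_r$.

Now take $G$, $G'$ and $\sigma$ from Proposition 11(2). Discard the split variables, the variables on changed edges or in violated clauses, and those with $p_{\ell_0}>1/(2D)$ in $G'$. The clauses that remain belong to $G'$, so this is a $0$-plan. Its cost is at most $\epsilon N$. Such a plan exists with probability $e^{-o(N)}$ along a subsequence, and concentration completes the proof. ∎

The next step uses a lemma on set systems, proved in Appendix B.

**Lemma 14.** *Let $\mathcal S$ be a family of subsets of a finite set. Suppose that $m$ independent uniform elements lie in a common member with probability at least $g>0$. For $1\le d\le m$, draw $d$ pairs of independent uniform elements. The probability that no member meets all the pairs is at most*
$$d\left(\frac{\log(2^d/g)}{\lfloor m/d\rfloor}\right)^2 .$$

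**Lemma 15.** *There is $\epsilon_0>0$, depending only on $K$, such that if $\alpha'\le\alpha_K$, $0<\epsilon\le\epsilon_0$ and $e_j(\alpha')\le\epsilon$, then*
$$e_{j+2}\big(\alpha'/(1+\epsilon^{1/28})\big)\le\epsilon^{8/7}.$$

*Proof.* Write $\epsilon=\eta^{2.8}$, $\delta=\eta^{0.1}$ and $\alpha''=\alpha'/(1+\delta)$. Constants below depend only on $K$.

*Step 1: spare variables.* Add *spare* variables until they form a fraction $\eta$ of the total. Draw a formula of density $\alpha''$ on all the variables, and erase the spare literals. We extend plans to the resulting clauses as follows. A shortened clause must contain a true literal or a discarded variable, and each empty clause costs $1$.

For any instance on the original variables, let $\chi$ be the fraction of literals that are false and undiscarded in all optimal plans. Let $k$ be the probability that a new full clause raises the minimum cost. Then $k\ge\chi^K$. A new clause with erasures raises the cost with probability
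$$(1-\eta)^Kk+\big(\eta+(1-\eta)\chi\big)^K-\big((1-\eta)\chi\big)^K\le(1+\delta)(1-\eta)^Kk+C\eta^K\delta^{1-K}.$$
Interpolate linearly between the Poisson intensities of the old formula and the erased one. The derivative of the expected cost is at most $CN\eta^K\delta^{1-K}\le CN\eta^{2.8}$.

Put the spare variables at level $j+1$, and discard one variable of each empty clause. We obtain a $(j+1)$-plan of expected cost at most $C\eta^{2.8}N$ in which the spins of the spare variables can be chosen freely. From now on, $N$ denotes the new number of variables.

*Step 2: requests.* Give each variable $v$ a uniform time $u_v\in[0,1]$ and a uniformly chosen literal, its *request*. A literal is *good* in a $(j+2)$-plan if it is true, undiscarded and at level at most $j+1$.

Let $1/\theta=\lceil\eta^{-0.01}\rceil$. The *price* of a plan at time $s$ is its cost plus $\theta$ for each request with $u_v\le s$ that is not good. The minimum price $c(s)$ is nondecreasing and is a multiple of $\theta$. By Step 1 and exchangeability, $\mathbb Ec(\eta)\le C\eta^{2.8}N$.

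Put $m=\lceil\eta^{-1.7}\rceil$ and $h=2m/N$. The function $c$ has at most $c(\eta)/\theta$ jumps. So for some $s\le\eta-h$, the event $\mathcal E=\{c(s+h)=c(s)\}$ fails with probability at most $Cm\eta^{1.8}/\theta\le1/2$.

On $\mathcal E$, choose a plan that is optimal at time $s+h$. It is also optimal at time $s$, and all the *late* requests, those with times in $(s,s+h]$, are good in it. We will show that for each variable $v$,
$$\mathbb P(\mathcal E,\ v\text{ is discarded})\le C\eta^{3.3}+o(1).\tag{9}$$
Summing (9) over $v$ and using concentration gives $e_{j+2}(\alpha'')\le2C\eta^{3.3}\le\eta^{3.2}$, as required.

*Step 3: reinserting $v$.* Except with probability $\eta^4+o(1)$, the variable $v$ occurs in $d\le1/(2K\theta)$ clauses, once in each, and their other variables are distinct. Let $\mathcal N$ consist of $v$ and these variables, so that $\theta|\mathcal N|\le1/2$.

The *reduced instance* omits these $d$ clauses and the requests on $\mathcal N$. Let $c^-$ be its minimum price at time $s$. Let $\mathcal S_b$ be the set of its plans with price at most $b$ at time $s$.

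On the event in (9), the number $b=c(s)-1$ has two properties.

(i) Some plan in $\mathcal S_b$ makes all late requests of the reduced instance good. Indeed, take the chosen plan and stop discarding $v$, which is now isolated.

(ii) No plan in $\mathcal S_b$ has a good literal, other than that of $v$, in each of the $d$ clauses. Otherwise we could put $v$ at level $j+2$ and get a plan of the full instance with price at most $b+1/2<c(s)$.

Also $c^-\le b\le c^-+1/2$, since we may always discard $v$. Given the reduced instance up to time $s$, there are thus at most $1/\theta$ possible values of $b$.

Omitting the requests on $\mathcal N$ has the same effect on the law as conditioning their times to exceed $s+h$. That event has probability at least $1/2$. At the cost of a factor two, we may therefore take all times to be independent of $\mathcal N$, and count only the outcomes in that event.

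Condition on the reduced formula, on the requests up to time $s$, and on $\mathcal N$ avoiding their variables. Up to an error $o(1)$, the late requests and the other literals of the $d$ clauses are then independent uniform literals on the remaining variables. There are at least $m$ late requests except with probability $e^{-\Omega(m)}$.

Fix $b$. If $m$ uniform literals are all good in some plan of $\mathcal S_b$ with probability less than $\eta^4$, then (i) has probability $O(\eta^4)$. Otherwise, apply Lemma 14 to the sets of good literals. Each clause supplies a pair because $K-1\ge2$. So (ii) has probability $O(\eta^{3.35})$. Summing over $b$ proves (9). ∎

### C. Completion of the proof

Choose $\epsilon\le\epsilon_0$ so small that the numbers $\epsilon_k=\epsilon^{(8/7)^k}$ satisfy $\alpha_0\prod_{k\ge0}(1+\epsilon_k^{1/28})^{-1}>\alpha/t$. Take $D$ and $\ell_0$ from Lemma 13. By Lemma 15 and monotonicity in the density,
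$$e_{2k}(\alpha/t)\le\epsilon_k\qquad\text{for all }k.$$

Take an optimal $2k$-plan, and put $\ell=\ell_0+3k$. Consider whitening with random positions and idle sockets, away from the discarded variables.

A variable of positive level supports only clauses that contain a higher level. So all such variables are white by round $2k$, after which only core clauses matter. In the core, (8) and $K\ge3$ give $Dp_{i+1}\le\max(Dp_i)^2$, hence $p_{\ell_0+k}\le2^{-2^k}$.

By the Cauchy–Schwarz inequality, the fraction of clauses within distance $2\ell+1$ of a discarded variable is at most $e^{C\ell}\sqrt{\epsilon_k}$. This holds with high probability along a subsequence.

By compactness, there is therefore a typical process $X$ at density $\alpha/t$ such that, in $X^{\rm coup}$, a clause at any position is $\ell$-defective with probability at most
$$K2^{-2^k}+e^{C\ell}\sqrt{\epsilon_k}.$$
This is doubly exponentially small in $k$. Fix $k$ so that it is below $\frac13e^{-A\ell}$.

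The local limit of the coupled formula of density $\alpha$ is the coupled tree of this ensemble. The algorithm supplies the independent Poisson numbers of idle sockets itself. Being $\ell$-defective is a local property. So Theorem 1 yields, in linear time and with high probability, an assignment with at most $e^{-A\ell}N$ defective clauses, provided $A$ was chosen to absorb the constant number $\alpha L$ of clauses per $N$; equivalently, fix $k$ so that the probability above is below $e^{-A\ell}/(3+3\alpha L)$. Lemma 12 turns this assignment into a solution. ∎

## X. Conclusions

Whatever local structure exists in a sparse random factor graph can be found by a local algorithm after coupling, at a relative loss of at most $K(K-1)/(2W)$ in density. For $K$-SAT this shows that the method of algorithmic lower bounds proposed in [1], [5], [6] loses nothing in the limit.

Three questions remain. The first is whether a practical algorithm, such as survey-guided decimation, achieves the same threshold. The second is the best constant in place of $K(K-1)/2$ when $K\ge3$. The third is to extend Section IX, which uses $K\ge3$ and the form of the clauses, to exact graph colouring.

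## Appendix A. Proof of Lemma 7

Represent an output of $x$ by its vector $g=(g(a))_a$ of likelihood ratios with respect to $P_x$. Call it *bad* if some coordinate lies in $(0,\gamma')$. Choose $\gamma'$ so that bad outputs have probability at most $\gamma$ under every input. Partition the other outputs into finitely many cells $U$ on which $g_U\le g\le(1+\gamma)g_U$ coordinatewise.

On input $a$, the channel $\nu$ outputs the cell $U$ with probability $(1-\gamma)g_U(a)P_x(U)$, a blank with probability $\gamma$, and $a$ itself otherwise.

To obtain $E_\gamma x$ from $\nu$, replace a cell $U$ by a sample from $P_x(\cdot\mid U)$. Use the occasions on which $a$ is revealed to supply the missing mass.

To obtain $\nu$ from $(1-2\gamma)x+2\gamma\Delta_\infty$, map each output of $x$ to its cell, or to the blank if it is bad. Since $(1-2\gamma)(1+\gamma)\le1-\gamma$, no output receives too much mass. The perfect component supplies the rest. ∎

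## Appendix B. Proof of Lemma 14

Let $g(\mathcal S,k)$ be the probability that $k$ uniform elements lie in a common member of $\mathcal S$. It is zero if $\mathcal S$ is empty. Let $\mathcal S_\omega$ consist of the members containing $\omega$, and put $m'=\lfloor m/d\rfloor$.

Suppose that $g(\mathcal S,k)\ge g'$ with $k\ge m'$. Call $\omega$ bad if $g(\mathcal S_\omega,k-m')<g'/2$, and let $\chi$ be the fraction of bad elements. Condition on the first bad element among the first $m'$ draws, if there is one. This gives $g'\le(1-\chi)^{m'}+g'/2$, and so $\chi\le\log(2/g')/m'$.

A random pair thus contains an element $\omega$ that is not bad, except with probability $\chi^2$. Pass to $\mathcal S_\omega$ and repeat, with $g'=g,g/2,\dots,g/2^{d-1}$. If all $d$ steps succeed, the final family is nonempty, and its members meet every pair. ∎
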